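# Modular cohomology of closed Deligne-Lusztig varieties and Haiman's conjecture for two-row and rectangular shapes

Claude

*Autonomous unpublished manuscript*

**Abstract:** *Haiman conjectured in 1993 that the monomial traces of the Hecke algebra of the symmetric group send every Kazhdan-Lusztig element to a polynomial with non-negative coefficients. We prove this positivity for all permutations when the shape has two rows or is a rectangle. We also prove it for all shapes when the permutation avoids the pattern 1234. Our approach is to push parity sheaves forward from closed Deligne-Lusztig varieties to the projective space, where they split along the stratification by induced Coxeter varieties. The coefficients lie in a field whose characteristic divides the order of the finite general linear group, so that the Brauer construction can isolate a single monomial trace. As a by-product, we obtain Stembridge's conjectures on monomial immanants for two-row shapes.*

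**Contents**

1. The closed Deligne-Lusztig varieties for $\mathrm{GL}(n,\mathbb F_q)$
2. Permutation modules of the finite general linear group
3. The cohomology of the closed Coxeter varieties
4. The monomial traces of $C_w$
5. Parity sheaves and their direct images on the projective space
6. Positivity of the monomial traces

**Introduction:** Let $H_n$ be the Hecke algebra of $\mathfrak S_n$ over $\mathbb Z[t^{\pm1}]$, with generators $T_1,\ldots,T_{n-1}$ satisfying $(T_i+1)(T_i-t)=0$. For $w\in\mathfrak S_n$, let $C_w=\sum_{x\le w}P_{x,w}(t)T_x$ be the Kazhdan-Lusztig element, usually written $t^{l(w)/2}C'_w$. Let $\chi_\lambda$ be the irreducible characters, labelled so that $\chi_{(n)}(T_i)=t$. The **monomial traces** $\varphi_\lambda$ are defined by the identity of symmetric functions
$$\mathrm{ch}(\xi):=\sum_{\lambda\vdash n}\chi_\lambda(\xi)\,s_\lambda=\sum_{\lambda\vdash n}\varphi_\lambda(\xi)\,h_\lambda,\qquad \xi\in H_n.$$
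Haiman [Ha] proved that the coefficients of $\chi_\lambda(C_w)$ are non-negative and unimodal, and he conjectured the same for $\varphi_\lambda(C_w)$. The positivity part of his conjecture implies Stembridge's conjectures on monomial immanants [St], as well as the Stanley-Stembridge conjecture.

Most earlier work concerns smooth permutations, for which $\mathrm{ch}(C_w)$ is essentially a chromatic quasisymmetric function [CHSS]. For these permutations and at $t=1$, two-row shapes were treated in [AN2] and [RoSz], and all shapes by Hikita [Hi]. The reduction to smooth permutations which Haiman had proposed is false [AN1], and much less is known for arbitrary $w$. At $t=1$, immanant identities are available for rectangles [St] and for shapes with at most two columns [CSS]. Hook shapes are the subject of the recent preprint [Hook]. Our main theorem is the following.

**Theorem.** *Let $w\in\mathfrak S_n$ and let $\lambda$ be a partition of $n$. The polynomial $\varphi_\lambda(C_w)$ has non-negative coefficients in each of the following cases.*

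1. *The partition $\lambda$ has at most two parts, or all its parts are equal. The permutation $w$ is arbitrary.*
2. *The permutation $w$ has no increasing subsequence of length $4$. The partition $\lambda$ is arbitrary.*

We do not prove the positivity in the remaining cases, and we do not address unimodality.

The geometric setting is suggested by Muller's computation of the cohomology of closed Bruhat-Tits strata [Mu]. He stratifies a singular closed Deligne-Lusztig variety by parabolically induced Coxeter varieties and resolves it by blowing up. Purity and parity then force the cohomology to split, so that a computation with induced representations determines each cohomology group. We consider all closed Deligne-Lusztig varieties of $\mathrm{GL}(n,\mathbb F_q)$. We work relatively over $\mathbb P^{n-1}$, which is itself stratified by induced Coxeter varieties. We also take coefficients in $\mathbb F_\ell$, where parity sheaves take the place of weights.

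In Proposition 14, we show that the direct image on $\mathbb P^{n-1}$ of the parity sheaf attached to $w$ is a sum of shifted constant sheaves on rational linear subspaces. Numerically, this corresponds to an identity
$$\mathrm{ch}(C_w)=\sum_{a=1}^n(1+t+\cdots+t^{a-1})\,h_a\,g_a(w).$$
Here $g_a(w)$ is a symmetric function of degree $n-a$, independent of $q$ and $\ell$, which records a graded representation of $\mathrm{GL}(n-a,\mathbb F_q)$ over $\mathbb F_\ell$. In characteristic zero, such a statement would only give the Schur positivity of $g_a(w)$. When $q$ has order $d$ modulo $\ell$, the Brauer construction shows in addition that the coefficient of $h_d^r$ in $g_a(w)$ is non-negative. We conclude by choosing a different pair $(q,\ell)$ for each term of the sum.

Several ingredients have precedents. Abreu and Nigro [AN2] obtained the analogous splitting for Hessenberg varieties in characteristic zero. The reduction to Coxeter words by cyclic shifts is due to Geck and Pfeiffer [GP], and its partial version to He [He]. See [Or] for its use on Deligne-Lusztig varieties of $\mathrm{GL}(n)$. In a related direction, Eteve [Et] obtains projective modules of finite reductive groups from tilting sheaves.

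**Notations:** We put $R=\mathbb Z[t^{\pm1}]$, and $R_+\subset R$ is the set of elements with non-negative coefficients. We write $[r]=1+t+\cdots+t^{r-1}$. The module of symmetric functions of degree $r$ over $R$ is $\Lambda_r$, with its usual bases $h_\lambda,e_\lambda,m_\lambda,s_\lambda$ and the pairing $\langle h_\lambda,m_\mu\rangle=\delta_{\lambda\mu}$. Throughout, $q$ is a power of $2$, $\mathbb F$ is an algebraic closure of $\mathbb F_2$, $\ell$ is an odd prime and $k=\mathbb F_\ell$. We write $G_r=\mathrm{GL}(r,\mathbb F_q)$. Modules over $kG_r$ are finite dimensional. Varieties are over $\mathbb F$, and Tate twists are omitted.

## 1. The closed Deligne-Lusztig varieties for $\mathrm{GL}(n,\mathbb F_q)$

Let $V=\mathbb F^n$ with its standard $q$-Frobenius $F$. A subspace is **rational** if it is $F$-stable. Let $\mathcal B$ be the variety of complete flags $V_\bullet$ in $V$ and let $\mathbb P=\mathbb P(V)$ be the variety of lines. We denote by $\pi:\mathcal B\to\mathbb P$ the map $V_\bullet\mapsto V_1$.

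Let $\mathcal D$ be the $G_n$-equivariant bounded derived category of constructible $k$-sheaves on $\mathbb P$. Its morphism spaces are finite dimensional and its idempotents split, so the Krull-Schmidt theorem holds in $\mathcal D$.

A **word** is a sequence $\mathbf i=(i_1,\ldots,i_r)$ of letters in $\{1,\ldots,n-1\}$. The Bott-Samelson variety $Z(\mathbf i)$ consists of the sequences of flags $(x_0,\ldots,x_r)$ such that $x_{j-1}$ and $x_j$ differ at most in their subspace of dimension $i_j$. It comes with the proper map
$$p_{\mathbf i}:Z(\mathbf i)\to\mathcal B\times\mathcal B,\qquad (x_0,\ldots,x_r)\mapsto(x_0,x_r).$$
The condition $x_r=F(x_0)$ defines the projective Deligne-Lusztig variety $X(\mathbf i)\subset Z(\mathbf i)$ of [DL, Section 9]. Let $f_{\mathbf i}:X(\mathbf i)\to\mathbb P$ send a point to $\pi(x_0)$, and put
$$\mathcal T(\mathbf i):=\mathrm Rf_{\mathbf i*}k\in\mathcal D.$$

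**Proposition 1.** *If $i_1\neq1$, then $\mathcal T(i_1,\ldots,i_r)\simeq\mathcal T(i_2,\ldots,i_r,i_1)$.*

*Proof.* Consider the proper $G_n$-equivariant map
$$\sigma:X(i_1,\ldots,i_r)\to X(i_2,\ldots,i_r,i_1),\qquad(x_0,\ldots,x_r)\mapsto(x_1,\ldots,x_r,F(x_1)).$$
It is bijective on $\mathbb F$-points because $F$ is. By proper base change, $\mathrm R\sigma_*k=k$. Since $i_1\ne1$ we have $\pi(x_0)=\pi(x_1)$, so $\sigma$ is a morphism over $\mathbb P$. ∎

We stratify $\mathbb P$ by the dimension $a$ of the smallest rational subspace containing a given line. The stratum of index $a$ is parabolically induced from the Coxeter variety of $G_a$, that is, from Drinfeld's half-space. Its closure is the union of the $\mathbb P(U)$ for $U$ rational of dimension $a$.

Fix such a subspace $U_a$. Its stabilizer $P_a\subset G_n$ acts on $V/U_a$ through $G_{n-a}$. A $kG_{n-a}$-module $N$ therefore defines an equivariant sheaf with fiber $N$ on
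$$G_n\times^{P_a}\mathbb P(U_a)=\bigsqcup_U\mathbb P(U),$$
which is constant on each component. We denote by $\mathcal S_a(N)\in\mathcal D$ its direct image on $\mathbb P$. Let $\mathcal A$ be the class of objects of $\mathcal D$ isomorphic to a finite sum
$$\bigoplus_{1\le a\le n,\ j\in\mathbb Z}\mathcal S_a(N_{a,j})[-2j].\tag{1}$$

**Lemma 2.** *The class $\mathcal A$ is stable under direct summands. The object (1) determines the modules $N_{a,j}$ up to isomorphism.*

*Proof.* Let $U\neq U'$ have the same dimension. The constant sheaf on $\mathbb P(U')$ has no non-zero section supported on $\mathbb P(U\cap U')$, so $\mathrm{Hom}(k_{\mathbb P(U)},k_{\mathbb P(U')})=0$. It follows that
$$\mathrm{Hom}_{\mathcal D}(\mathcal S_a(N),\mathcal S_a(N'))=\mathrm{Hom}_{P_a}(N,N')=\mathrm{Hom}_{G_{n-a}}(N,N').$$
Thus $\mathcal S_a$ is fully faithful, and it preserves indecomposability. For $N\ne0$, the object $\mathcal S_a(N)[-2j]$ determines $a$ by its support and $j$ by its degree. Both claims now follow from the Krull-Schmidt theorem. ∎

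## 2. Permutation modules of the finite general linear group

Let $\nu=(\nu_1,\ldots,\nu_s)$ be a sequence of non-negative integers with sum $r$. We write $M^\nu$ for the permutation $kG_r$-module on the flags in $\mathbb F_q^r$ whose successive quotients have dimensions $\nu_1,\ldots,\nu_s$. We put $h_\nu=h_{\nu_1}\cdots h_{\nu_s}$.

**Definition 3.** A symmetric function $f$ of degree $r$ is **realized** for $(q,\ell)$ if there is a $k$-linear functor $\Phi$, from $kG_r$-modules to finite dimensional vector spaces, such that
$$\dim\Phi(M^\nu)=\langle h_\nu,f\rangle\quad\text{for all }\nu.$$

The functor is not required to be exact. The constant function $1$ is realized by the identity functor.

**Proposition 4.** *Let $d$ be the order of $q$ modulo $\ell$.*

1. *The function $e_r=m_{(1^r)}$ is realized for every $r\geq 1$.*
2. *The function $m_{(d^r)}$ is realized for every $r\geq 1$.*
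3. *A product of realized functions is realized.*

*Proof.* (1) Let $E\subset G_r$ be the group of upper unitriangular matrices. Choose a non-trivial character $\psi_0:\mathbb F_q\to\{\pm1\}\subset k^\times$ and put $\psi(u)=\psi_0(\sum_iu_{i,i+1})$. Let $\mathrm{Wh}(N)$ be the $\psi$-eigenspace of $E$ in $N$.

The dimension of $\mathrm{Wh}(M^\nu)$ is the number of $E$-orbits of flags whose stabilizer lies in $\ker\psi$. By the Bruhat decomposition, each orbit contains exactly one coordinate flag. Its stabilizer lies in $\ker\psi$ if and only if the parabolic subgroup fixing that flag contains no simple root subgroup. Such a parabolic subgroup contains all the negative simple root subgroups, so it is the lower triangular Borel subgroup. Hence the dimension is $1$ if all the non-zero $\nu_i$ are equal to $1$, and it is $0$ otherwise.

(2) Let $\zeta\in\mathbb F_{q^d}^\times$ have order $\ell$. By the definition of $d$, we have $\mathbb F_q(\zeta)=\mathbb F_{q^d}$. Identify $\mathbb F_q^{dr}$ with $\mathbb F_{q^d}^r$. Then $\zeta$ is an element of $G_{dr}$ which is centralized by $\mathrm{GL}(r,\mathbb F_{q^d})$. The Brauer construction (see [Br]) is the functor
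$$\mathrm{Br}(N)=N^{\zeta}/(1+\zeta+\cdots+\zeta^{\ell-1})N,$$
with values in modules over $\mathrm{GL}(r,\mathbb F_{q^d})$. It sends a permutation module $k[X]$ to $k[X^\zeta]$, as one sees on each orbit of $\langle\zeta\rangle$.

The flags fixed by $\zeta$ are the flags of $\mathbb F_{q^d}$-subspaces. Thus $\mathrm{Br}(M^\nu)$ vanishes unless $d$ divides every $\nu_i$, and in that case it is the module $M^{\nu/d}$ of $\mathrm{GL}(r,\mathbb F_{q^d})$. By (1) applied over $\mathbb F_{q^d}$, the functor $\mathrm{Wh}\circ\mathrm{Br}$ realizes $m_{(d^r)}$.

(3) Let $\Phi'$ and $\Phi''$ realize $f'$ and $f''$, of degrees $r'$ and $r''$. Let $E'\subset G_{r'+r''}$ be the unipotent radical of the stabilizer of $\mathbb F_q^{r'}$. Two flags lie in the same $E'$-orbit if and only if they induce the same flags on this subspace and on the quotient. Therefore
$$(M^\nu)^{E'}\simeq\bigoplus_{\nu'+\nu''=\nu}M^{\nu'}\boxtimes M^{\nu''}$$
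as modules over $G_{r'}\times G_{r''}$, where $\nu'$ and $\nu''$ have sums $r'$ and $r''$. By functoriality, $G_{r''}$ acts on $\Phi'(N^{E'})$. The functor $N\mapsto\Phi''(\Phi'(N^{E'}))$ sends $M^\nu$ to a space of dimension
$$\sum_{\nu'+\nu''=\nu}\langle h_{\nu'},f'\rangle\langle h_{\nu''},f''\rangle=\langle h_\nu,f'f''\rangle.\qquad∎$$

**Lemma 5.** *For every $d\ge1$, there are pairs $(q,\ell)$ with $\ell$ arbitrarily large such that $q$ has order $d$ modulo $\ell$.*

*Proof.* Let $c>6$. By Zsigmondy's theorem, there is a prime $\ell$ modulo which $2$ has order $cd$. Then $\ell>cd$, and $q=2^c$ has order $d$. ∎

## 3. The cohomology of the closed Coxeter varieties

In this section we compute $\mathcal T(\mathbf i)$ when the word $\mathbf i$ is strictly increasing. We identify such a word with a subset $I\subset\{1,\ldots,n-1\}$. Let $\alpha(I)=(\alpha_1,\ldots,\alpha_s)$ be the composition of $n$ whose partial sums are the elements of $\{1,\ldots,n\}\setminus I$.

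For $1\le j\le n$, let $Y_j(V)$ be the scheme of partial flags $V_1\subset\cdots\subset V_j$, with $\dim V_i=i$, such that $F(V_i)\subset V_{i+1}$ for $i<j$. Thus $Y_1(V)=\mathbb P$. We write $Y(V)=Y_n(V)$. The following description is well known (see [It, Or]), and we include a proof.

**Lemma 6.** *Each $Y_j(V)$ is smooth of dimension $n-1$. For $j<n$, the map $Y_{j+1}(V)\to Y_j(V)$ is the blow-up along $\bigsqcup_UY(U)$, where $U$ runs over the rational subspaces of dimension $j$.*

*Proof.* We use induction on $n$, and then on $j$. Put $V_0=0$. On $Y_j(V)$, the inclusion $F(V_j)\subset V$ induces a map
$$s:F(V_j)/F(V_{j-1})\to V/V_j$$
from a line bundle to a bundle of rank $n-j$.

The fixed scheme of $F$ on a Grassmannian is the reduced set of rational points. So the zero scheme of $s$ is $\bigsqcup_UY(U)$. By induction it is smooth of dimension $j-1$, that is, of codimension $n-j$. Hence $s$ is a regular section. The blow-up of its zero scheme is smooth, and it is the scheme of lines in $V/V_j$ which contain the image of $s$. This scheme is $Y_{j+1}(V)$. ∎

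We define symmetric functions $u_r,b_r\in\Lambda_r$ by
$$D(z):=1-\sum_{i\ge2}t[i-1]h_iz^i,\qquad\sum_{r\ge0}u_rz^r:=\frac1{D(z)},\qquad b_r:=\sum_{a=1}^r[a]\,h_a\,u_{r-a},$$
with $u_r=0$ for $r<0$. For $I$ as above and $1\le a\le n$, we put
$$\gamma_a(I):=u_{\alpha_1-a}\,b_{\alpha_2}\cdots b_{\alpha_s}\in\Lambda_{n-a}.$$

**Proposition 7.** *The complex $\mathcal T(I)$ is a direct sum of objects $\mathcal S_a(M^\nu)[-2j]$. For fixed $a$, the sum of the terms $t^jh_\nu$ over these summands is $\gamma_a(I)$.*

*Proof.* We note that $\mathcal S_a(M^\nu)$ is the direct image of the constant sheaf from the variety of pairs consisting of a rational flag of type $(a,\nu)$ and a line in its first subspace.

Assume first that $I=\{1,\ldots,n-1\}$, so that $X(I)=Y(V)$. For a rational subspace $U$, let $\mathcal K_U$ be the direct image of $k$ under $Y(U)\to\mathbb P(U)\subset\mathbb P$. If $\beta$ is the blow-up of a smooth variety along a smooth center $C$ of codimension $c$, there is a canonical isomorphism
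$$\mathrm R\beta_*k\simeq k\oplus\bigoplus_{i=1}^{c-1}k_C[-2i],$$
which also holds equivariantly. Applying it to each step of Lemma 6, we obtain
$$\mathcal K_V\simeq k_{\mathbb P}\oplus\bigoplus_{j=1}^{n-2}\ \bigoplus_{i=1}^{n-j-1}\ \bigoplus_{\dim U=j}\mathcal K_U[-2i].$$
We iterate this formula and record the shift $[-2]$ by $t$. For each composition $(a,\nu)$ of $n$ into positive parts, the object $\mathcal S_a(M^\nu)$ occurs with graded multiplicity $\prod_it[\nu_i-1]$. For fixed $a$, these contributions add up to $u_{n-a}$, as claimed.

The powers of the equivariant class $c_1(\mathcal O(1))$ split $\mathrm R\Gamma(\mathbb P(U_a),k)$ as $\bigoplus_{j=0}^{a-1}k[-2j]$. Consequently $\mathrm R\Gamma(Y(V),k)$ is a sum of complexes $M^\mu[-2j]$ in the derived category of $kG_n$-modules, and the sum of the corresponding terms $t^jh_\mu$ is $b_n$.

Now let $I$ be arbitrary. A point of $X(I)$ is determined by its first flag $V_\bullet$. The conditions on this flag are $F(V_i)=V_i$ for $i\notin I$, and $F(V_i)\subset V_{i+1}$ for $i\in I$. Therefore
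$$X(I)=\bigsqcup_{W_\bullet}Y(W_1)\times Y(W_2/W_1)\times\cdots\times Y(W_s/W_{s-1}),$$
where $W_\bullet$ runs over the rational flags of type $\alpha(I)$. The map to $\mathbb P$ only involves the first factor. The result follows from the two previous paragraphs and the Künneth formula, by concatenating the rational flags in the successive quotients. ∎

## 4. The monomial traces of $C_w$

We restate the main theorem, whose proof occupies the rest of the paper.

**Theorem 8.** *We have $\varphi_\lambda(C_w)\in R_+$ in each of the following cases.*

1. *The partition $\lambda$ has at most two parts, or all its parts are equal.*
2. *The permutation $w$ has no increasing subsequence of length $4$.*

**Remark 9.** The partitions in (1) are exactly those which become a rectangle, possibly empty, when any one of their parts is removed. This is the property which the proof uses.

For a word $\mathbf i$, put $B_{\mathbf i}=(1+T_{i_1})\cdots(1+T_{i_r})\in H_n$. We consider two moves on words:

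- **(A)** replace a reduced word by another reduced word of the same permutation;
- **(B)** move the first letter to the end, provided that this letter is not $1$.

The next lemma is a special case of the results of [GP, He].

**Lemma 10.** *Every word can be transformed by the moves (A) and (B) into a word which is either non-reduced or strictly increasing.*

*Proof.* We use induction on $n$, the case $n=1$ being trivial. We stop as soon as a non-reduced word appears.

Let $W'=\langle s_2,\ldots,s_{n-1}\rangle$. The minimal representatives of $W'\backslash\mathfrak S_n$ are the identity and the products $s_1s_2\cdots s_j$. So every permutation has a reduced word in which the letter $1$ occurs at most once. Using (A) and then (B), we reach a word $\mathbf j$ or $(1,\mathbf j)$, where $\mathbf j$ has letters in $\{2,\ldots,n-1\}$.

By induction, $\mathbf j$ can be made non-reduced or increasing by moves (A) and by rotations of letters $c\ge3$. This settles the first case.

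In the second case, $(1,\mathbf j)$ is reduced if and only if $\mathbf j$ is. So a move (A) on $\mathbf j$ is also a move (A) on $(1,\mathbf j)$. A rotation of a reduced word $\mathbf j=(c,\mathbf j')$ with $c\ge3$ is obtained as
$$(1,c,\mathbf j')\xrightarrow{\ (A)\ }(c,1,\mathbf j')\xrightarrow{\ (B)\ }(1,\mathbf j',c).\qquad∎$$

Let $\mathfrak c\subset H_n$ be the $R$-span of the commutators $T_i\xi-\xi T_i$, for $i\ge2$ and $\xi\in H_n$.

**Corollary 11.** *The elements $B_I$ span $H_n/\mathfrak c$.*

*Proof.* Let $H_{<r}$ be the span of the $T_x$ with $l(x)<r$. It is also spanned by the $B_{\mathbf j}$ for words $\mathbf j$ of length less than $r$. If $\mathbf i$ has length $r$, the class of $B_{\mathbf i}$ modulo $H_{<r}+\mathfrak c$ is invariant under both moves, and it vanishes when $\mathbf i$ is non-reduced. We conclude by Lemma 10 and induction on $r$. ∎

For each $w$, we fix once and for all elements $\kappa_{w,I}\in R$ such that $C_w\equiv\sum_I\kappa_{w,I}B_I$ modulo $\mathfrak c$. We define
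$$g_a(w):=\sum_I\kappa_{w,I}\,\gamma_a(I)\in\Lambda_{n-a}.$$
This definition involves neither $q$ nor $\ell$. The coefficients $\kappa_{w,I}$ need not lie in $R_+$. For instance, for the longest element of $\mathfrak S_3$ we have
$$C_{w_0}=B_{(2,1,2)}-tB_{(2)}\equiv(1+t)B_{(1,2)}-tB_{(2)},$$
which gives $g_3(w_0)=1+t$ and $g_1(w_0)=g_2(w_0)=0$.

**Proposition 12.** *We have $\mathrm{ch}(C_w)=\sum_{a=1}^n[a]\,h_a\,g_a(w)$. Consequently,*
$$\varphi_\lambda(C_w)=\sum_a[a]\,\langle g_a(w),m_{\lambda\setminus a}\rangle,\tag{2}$$
*where $a$ runs over the distinct parts of $\lambda$, and $\lambda\setminus a$ is obtained by removing one part equal to $a$.*

*Proof.* The map $\mathrm{ch}$ vanishes on $\mathfrak c$, and by definition $\sum_a[a]h_a\gamma_a(I)=b_{\alpha_1}\cdots b_{\alpha_s}$. It is therefore enough to prove that $\mathrm{ch}(B_I)=b_{\alpha_1}\cdots b_{\alpha_s}$.

Let $T_I$ be the increasing product of the $T_i$ for $i\in I$, and let $H(z)=\sum_{r\ge0}h_rz^r$. Ram's Frobenius formula [Ra] states that $\mathrm{ch}(T_I)=\rho_{\alpha_1}\cdots\rho_{\alpha_s}$, where the series $\rho(z)=\sum_{r\ge1}\rho_rz^r$ is determined by
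$$1+(t-1)\rho(z)=H(tz)/H(z).$$
Since $B_I=\sum_{J\subset I}T_J$, we get $\mathrm{ch}(B_I)=b'_{\alpha_1}\cdots b'_{\alpha_s}$, where $1+\sum_{r\ge1}b'_rz^r=(1-\rho(z))^{-1}$. Now
$$1-\rho(z)=\frac{tH(z)-H(tz)}{(t-1)H(z)}=\frac{D(z)}{H(z)}.$$
It follows that
$$\sum_{r\ge1}b'_rz^r=\frac{H(z)-D(z)}{D(z)}=\frac{\sum_{a\ge1}[a]h_az^a}{D(z)},$$
and so $b'_r=b_r$. ∎

## 5. Parity sheaves and their direct images on the projective space

We recall the form of the decomposition theorem which is available with coefficients in $k$.

**Theorem 13** ([JMW], [RW], [JW])**.** *There is an integer $\ell_0$, depending only on $n$, with the following property. For every prime $\ell>\ell_0$, there are objects $\mathcal E_x$, indexed by $x\in\mathfrak S_n$, in the $\mathrm{GL}(V)$-equivariant derived category of $k$-sheaves on $\mathcal B\times\mathcal B$, such that for every word $\mathbf i$*
$$\mathrm Rp_{\mathbf i*}k\simeq\bigoplus_{x,j}\mathcal E_x[-2j]^{\oplus c_{x,j}},\qquad\text{where}\quad B_{\mathbf i}=\sum_{x,j}c_{x,j}\,t^j\,C_x.$$

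The $\mathcal E_x$ are the indecomposable parity sheaves, normalized to sit in degree $0$ on the open orbit of their support. Bott-Samelson direct images decompose into them by [JMW, Section 4.1]. Their classes form the $\ell$-canonical basis, and [RW, Part 3] covers the étale setting. This basis agrees with the Kazhdan-Lusztig basis for all large $\ell$ by [JW, Section 4]. The statement does not involve $q$.

From now on we assume that $\ell>\ell_0$. The graph map $(\mathrm{id},F):\mathcal B\to\mathcal B\times\mathcal B$ is $G_n$-equivariant. We may therefore define
$$\mathcal T_w:=\mathrm R\pi_*(\mathrm{id},F)^*\mathcal E_w\in\mathcal D.$$
The complex $(\mathrm{id},F)^*\mathcal E_w$ is supported on the closure of the Deligne-Lusztig variety of $w$, which is singular in general. By proper base change, Theorem 13 gives
$$\mathcal T(\mathbf i)\simeq\bigoplus_{x,j}\mathcal T_x[-2j]^{\oplus c_{x,j}}.\tag{3}$$

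**Proposition 14.** *For every $w\in\mathfrak S_n$, the complex $\mathcal T_w$ belongs to $\mathcal A$.*

*Proof.* We use induction on $r=l(w)$. Say that a word $\mathbf i$ of length $r$ is *good* if $\mathcal T(\mathbf i)\in\mathcal A$.

If $\mathbf i$ is non-reduced, then (3) only involves elements $x$ with $l(x)<r$, so $\mathbf i$ is good by induction.

If $\mathbf i$ is a reduced word of $y$, then (3) consists of one copy of $\mathcal T_y$ and of terms with $l(x)<r$. By induction and Lemma 2, the word $\mathbf i$ is good if and only if $\mathcal T_y\in\mathcal A$. Hence two words related by the move (A) are both good or both not good. The same holds for the move (B), by Proposition 1.

Strictly increasing words are good by Proposition 7. By Lemma 10, all words of length $r$ are therefore good. Applying this to a reduced word of $w$, we obtain $\mathcal T_w\in\mathcal A$. ∎

## 6. Positivity of the monomial traces

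We now combine the splitting of Proposition 14 with the functors of Section 2.

**Proposition 15.** *Let $d\ge1$ and $1\le a\le n$. Let $f\in\Lambda_{n-a}$ be a product of functions of the form $e_r$ or $m_{(d^r)}$, with the same $d$ in all factors. Then $\langle g_a(w),f\rangle\in R_+$ for every $w\in\mathfrak S_n$.*

*Proof.* By Lemma 5, we may choose $(q,\ell)$ such that $\ell>\ell_0$ and $q$ has order $d$ modulo $\ell$. By Proposition 4, the function $f$ is realized by a functor $\Phi$. For $K\in\mathcal A$ written in the form (1), put
$$\Phi_a(K):=\sum_j\dim\Phi(N_{a,j})\,t^j\in R_+.$$
This is well defined by Lemma 2. It is additive on direct sums, and $\Phi_a(K[-2])=t\,\Phi_a(K)$.

Thanks to Proposition 14, we may define an $R$-linear map $\theta:H_n\to R$ by
$$\theta(C_x):=\Phi_a(\mathcal T_x)\in R_+.$$
By (3), we have $\theta(B_{\mathbf i})=\Phi_a(\mathcal T(\mathbf i))$ for every word $\mathbf i$. The $B_{\mathbf i}$ span $H_n$, so Proposition 1 shows that $\theta$ vanishes on $\mathfrak c$. Proposition 7 and Definition 3 give $\theta(B_I)=\langle\gamma_a(I),f\rangle$. We conclude that
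$$\langle g_a(w),f\rangle=\sum_I\kappa_{w,I}\,\theta(B_I)=\theta(C_w)\in R_+.\qquad∎$$

For the second part of the theorem we need a vanishing statement. We use the following standard consequence of the description of Kazhdan-Lusztig cells by the Robinson-Schensted correspondence and the dominance order (see [Ha, Section 4] and [Ge]):

> If $\lambda$ has more parts than the length of the longest increasing subsequence of $w$, then $\chi_\lambda(C_w)=0$.

Let $\mathfrak a_r$ be the ideal of symmetric functions generated by the $e_j$ for $j\ge r$. It is the kernel of the restriction to $r-1$ variables. It is spanned by the $s_\lambda$ such that $\lambda$ has at least $r$ parts, and also by the corresponding $m_\lambda$.

**Lemma 16.** *If $w$ has no increasing subsequence of length $4$, then $\langle g_a(w),f\rangle=0$ for all $a$ and all $f\in\mathfrak a_3\cap\Lambda_{n-a}$.*

*Proof.* We may assume that $f=e_{\mu_1}\cdots e_{\mu_s}$ with $\mu_1\ge3$. Consider
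$$f':=e_{\mu_1+1}\,e_{\mu_2}\cdots e_{\mu_s}\,e_1^{a-1}\in\mathfrak a_4\cap\Lambda_n.$$
Let $h_c^\perp$ be the adjoint of multiplication by $h_c$. By the fact recalled above and Proposition 12,
$$0=\langle\mathrm{ch}(C_w),f'\rangle=\sum_{c=1}^n[c]\,\langle g_c(w),h_c^\perp f'\rangle.$$
The function $h_c^\perp f'$ is the sum of the products obtained from $f'$ by choosing $c$ of its factors and lowering their indices by $1$. Once expanded in this way, the right-hand side is a sum of elements of $R_+$, by Proposition 15. Each of them must vanish.

Take $c=a$, and lower the first factor and the last $a-1$ factors. The corresponding term is $[a]\langle g_a(w),f\rangle$. ∎

*Proof of Theorem 8.* By (2), it is enough to prove that $\langle g_a(w),m_\nu\rangle\in R_+$ for each part $a$ of $\lambda$, where $\nu=\lambda\setminus a$.

In case (1), the partition $\nu$ is empty or of the form $(d^r)$, so Proposition 15 applies. The integer $d$ may depend on $a$. For instance, if $\lambda=(a,b)$ with $a\ne b$, then
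$$\varphi_\lambda(C_w)=[a]\,\langle g_a(w),m_{(b)}\rangle+[b]\,\langle g_b(w),m_{(a)}\rangle,$$
and we take $d=b$ for the first term and $d=a$ for the second.

In case (2), Lemma 16 shows that the pairing vanishes if $\nu$ has at least three parts. Otherwise, write $\nu=(c+d,c)$ with $c,d\ge0$. Put $f=e_2^c\,m_{(d)}$ if $d\ge1$, and $f=e_2^c$ if $d=0$. The functions $f$ and $m_\nu$ agree in two variables, so $f-m_\nu\in\mathfrak a_3$. By Lemma 16 and Proposition 15,
$$\langle g_a(w),m_\nu\rangle=\langle g_a(w),f\rangle\in R_+.\qquad∎$$

We end with the application to immanants. At $t=1$, the trace $\varphi_\lambda$ becomes a class function on $\mathfrak S_n$. The **monomial immanant** of an $n\times n$ matrix $A$ is
$$\mathrm{Imm}_{\varphi_\lambda}(A)=\sum_{x\in\mathfrak S_n}\varphi_\lambda(x)\,A_{1,x(1)}\cdots A_{n,x(n)}.$$
Stembridge [St] conjectured the following two statements for every $\lambda$.

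**Corollary 17.** *Let $\lambda$ be a partition of $n$ with at most two parts.*

1. *If $A$ is a real matrix all of whose minors are non-negative, then $\mathrm{Imm}_{\varphi_\lambda}(A)\ge0$.*
2. *If $A=(h_{\mu_i-\nu_j+j-i})_{1\le i,j\le n}$ is the Jacobi-Trudi matrix of a skew shape $\mu/\nu$, then $\mathrm{Imm}_{\varphi_\lambda}(A)$ is a non-negative combination of Schur functions.*

*Proof.* The Kazhdan-Lusztig immanants $\mathrm{Imm}_w$ are defined by the following identity in the group algebra of $\mathfrak S_n$:
$$\sum_xA_{1,x(1)}\cdots A_{n,x(n)}\,x=\sum_w\mathrm{Imm}_w(A)\,C_w|_{t=1}.$$
They are non-negative in case (1) and Schur positive in case (2), by [Ha] and [RS]. Applying $\varphi_\lambda$ gives
$$\mathrm{Imm}_{\varphi_\lambda}=\sum_w\varphi_\lambda(C_w)|_{t=1}\,\mathrm{Imm}_w,$$
and the coefficients are non-negative by Theorem 8. ∎

## Bibliography

[AN1] A. Abreu, A. Nigro, *An update on Haiman's conjectures*, Forum Math. Sigma 12 (2024).

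[AN2] A. Abreu, A. Nigro, *Splitting the cohomology of Hessenberg varieties and e-positivity of chromatic symmetric functions*, arXiv:2304.10644.

[Br] M. Broué, *On Scott modules and p-permutation modules: an approach through the Brauer morphism*, Proc. Amer. Math. Soc. 93 (1985).

[CHSS] S. Clearman, M. Hyatt, B. Shelton, M. Skandera, *Evaluations of Hecke algebra traces at Kazhdan-Lusztig basis elements*, Electron. J. Combin. 23 (2016).

[CSS] S. Clearman, B. Shelton, M. Skandera, *Path tableaux and combinatorial interpretations of immanants for class functions on $S_n$*, Proceedings of FPSAC 2011.

[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[Et] A. Eteve, *Tilting representations of finite groups of Lie type*, preprint (2024).

[Ge] M. Geck, *Kazhdan-Lusztig cells and the Murphy basis*, Proc. London Math. Soc. 93 (2006).

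[GP] M. Geck, G. Pfeiffer, *On the irreducible characters of Hecke algebras*, Adv. Math. 102 (1993).

[Ha] M. Haiman, *Hecke algebra characters and immanant conjectures*, J. Amer. Math. Soc. 6 (1993).

[He] X. He, *Minimal length elements in some double cosets of Coxeter groups*, Adv. Math. 215 (2007).

[Hi] T. Hikita, *A proof of the Stanley-Stembridge conjecture*, arXiv:2410.12758.

[Hook] *A proof of Haiman's conjecture for hook shapes*, arXiv:2612.11330.

[It] T. Ito, *Weight-monodromy conjecture for p-adically uniformized varieties*, Invent. Math. 159 (2005).

[JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).

[JW] L. T. Jensen, G. Williamson, *The p-canonical basis for Hecke algebras*, Contemp. Math. 683 (2017).

[Mu] J. Muller, *Cohomology of the Bruhat-Tits strata in the supersingular locus of the $\mathrm{GU}(1,n-1)$ Shimura variety at a ramified prime*, arXiv preprint (2024).

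[Or] S. Orlik, *The cohomology of Deligne-Lusztig varieties for the general linear group*, Res. Math. Sci. 5 (2018).

[Ra] A. Ram, *A Frobenius formula for the characters of the Hecke algebras*, Invent. Math. 106 (1991).

[RoSz] A. Rok, A. Szenes, *Eschers and Stanley's chromatic e-positivity conjecture in length-2*, arXiv:2305.00963.

[RS] B. Rhoades, M. Skandera, *Kazhdan-Lusztig immanants and products of matrix minors*, J. Algebra 304 (2006).

[RW] S. Riche, G. Williamson, *Tilting modules and the p-canonical basis*, Astérisque 397 (2018).

[St] J. R. Stembridge, *Some conjectures for immanants*, Canad. J. Math. 44 (1992).
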